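\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Que}[Thm]{Question}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rmk}[Thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}

\title[Tubes that do not concentrate in convex sets]{On the union of $\delta$-tubes that do not concentrate in convex sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Kakeya maximal estimate at dimension $(2-\sqrt2)(n-4)+3$ for $\delta$-tubes in $\R^n$ that satisfy the convex Wolff axioms. No separation of directions is assumed. This improves Wolff's bound $(n+2)/2$ for every $n\ge5$, and an example shows that one cannot go beyond $n-\lfloor(n-1)/4\rfloor$. We also show that $N$ essentially distinct tubes, with density at most $\Delta$ in every convex set, cover a volume $\gtrsim N^{2-\sqrt2}\Delta^{2\sqrt2-3}\delta^{n-1}$.
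\end{abstract}

\maketitle

\section{Introduction}

The Kakeya problem asks how much long thin tubes can overlap. A \textbf{$\delta$-tube} in $\R^n$ is a cylinder of height $1$ and radius $\delta/2$. A collection of $\delta$-tubes is \textbf{essentially distinct} if $|T\cap T'|\le c_0|T|$ for any two different members, where $0<c_0<1$ is fixed.

Ren \cite{Ren} proved that $N\lesssim\delta^{2-2n}$ essentially distinct tubes cover a volume $\gtrsim\sqrt N\delta^{n-1}$. He also proved that this is attained only if a positive portion of the tubes is packed into a convex set of comparable volume. We would like to know how far convex sets remain responsible for overlap when the union is much larger than this minimum. For a collection $\T$, define its \textbf{convex density} by
\[
\Delta=\Delta(\T)=\sup_{W\text{ convex}}\frac{1}{|W|}\sum_{T\in\T,\ T\subset W}|T|\ \ge1.
\]
The collection satisfies the \textbf{convex Wolff axioms} if $\Delta\lesssim1$. Tubes with $\delta$-separated directions are one example.

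\begin{Que}\label{q}
How small can $|\bigcup_{T\in\T}T|$ be, given $\#\T$ and $\Delta(\T)$?
\end{Que}

Suppose that $\#\T\sim\delta^{1-n}$ and $\Delta\lesssim1$. The hairbrush argument of Wolff \cite{Wolff} gives the volume bound $\delta^{n-s+\epsilon}$, and the corresponding maximal estimate, at dimension $s=(n+2)/2$ (see \cite[Section 2]{ZahlSurvey} for this formulation). Wang and Zahl \cite{WZ,GWZ} proved the volume bound with $s=3$ for $n=3$. For $n\ge4$, quadric hypersurfaces are a known obstruction to $s=n$; see \cite{Tao,GZ} for their role in the problem.

Much more is known when the directions are separated. Katz and Tao \cite{KT} reached Hausdorff dimension $(2-\sqrt2)(n-4)+3$ by sums-differences inequalities. Hickman, Rogers and Zhang \cite{HRZ} and Zahl \cite{Zahl} proved maximal estimates at dimension $(2-\sqrt2)n+O(1)$ by the polynomial method. A recent manuscript of OpenAI on local smoothing gives the Kakeya conjecture in all dimensions; see the accounts in \cite{XWang,Kul}. These results do not address Question~\ref{q}, and we do not use them. As far as we know, Wolff's coefficient $1/2$ of $n$ has not been improved in the literature under the convex Wolff axioms alone.

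In this article we raise that coefficient to $2-\sqrt2=0.585\ldots$. The results are stated in Section~\ref{bound}. In Section~\ref{example} we show that the coefficient cannot exceed $3/4$. We do not determine its sharp value. Section~\ref{lemma} collects some lemmas about the entropy of random incidences. Section~\ref{entropy} contains the main step, which bounds the multiplicity of a family in terms of the multiplicity of its subfamilies in suitable convex sets. The two main theorems are proved in Sections~\ref{pf1} and~\ref{pf2}.

The ingredients have the following sources. Paths of two tubes are counted in Wolff's hairbrush. Sorting such paths into subspaces that contain a given plane is the planebrush of Katz and Zahl \cite{KZ}, which Kulkarni \cite{Kul} extended to higher dimensions. Those arguments apply to plany families. We replace planiness by an entropy version of Guth's box estimate \cite{Guth}, which holds for every family. The new point is that the resulting convex sets are small enough for the estimate to be applied to itself.

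\medskip

Throughout, $0<\delta<1/100$, and $\T$ is a collection of $N\ge1$ essentially distinct $\delta$-tubes in the unit ball of $\R^n$. In particular $N\lesssim\delta^{2-2n}$. We write $|\cdot|$ for Lebesgue measure and $\|\cdot\|$ for the maximum norm. The constants in $\lesssim$, $\sim$ and $O(\cdot)$ depend only on $n$, $c_0$ and, where it occurs, $\epsilon$. We put
\[
d=n-1,\qquad \beta=\sqrt2-1,
\]
and we often use the identities $\beta(2+\beta)=1$ and $\beta(3+\beta)=1+\beta$.

\section{Bounds for the volume}\label{bound}

Our first theorem adds a power gain to Ren's bound. It has no loss in $\delta$.

\begin{Thm}\label{thm:vol}
For $n\ge2$,
\[
\Big|\bigcup_{T\in\T}T\Big|\gtrsim\Big(\frac{\sqrt N}{\Delta}\Big)^{3-2\sqrt2}\sqrt N\,\delta^{n-1}=N^{2-\sqrt2}\Delta^{2\sqrt2-3}\delta^{n-1}.
\]
\end{Thm}

The second theorem is the improvement of Wolff's estimate.

\begin{Thm}\label{thm:max}
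Let $n\ge4$, $s=(2-\sqrt2)(n-4)+3$ and $\epsilon>0$. For any measurable sets $Y(T)\subset T$,
\begin{equation}\label{eq:shade}
\Big|\bigcup_{T\in\T}Y(T)\Big|\gtrsim\delta^{n-s+\epsilon}\Delta^{-1}\sum_{T\in\T}\Big(\frac{|Y(T)|}{|T|}\Big)^s|T|.
\end{equation}
Consequently, with $s'=s/(s-1)$,
\begin{equation}\label{eq:max}
\Big\|\sum_{T\in\T}1_T\Big\|_{L^{s'}}\lesssim\delta^{1-n/s-\epsilon}\Delta^{1/s}\Big(\sum_{T\in\T}|T|\Big)^{1/s'}.
\end{equation}
\end{Thm}

\begin{Rmk}\hfill
\begin{enumerate}[(i)]
\item We have $s-(n+2)/2=(3/2-\sqrt2)(n-4)$, which is positive for all $n\ge5$.
\item By Ren's bound, a convex set $W$ that contains $N_W$ tubes has $|W|\gtrsim\sqrt{N_W}\delta^{n-1}$. Hence $\Delta\lesssim\sqrt N$. Theorem~\ref{thm:vol} is sharp for Ren's extremal examples, where $\Delta\sim\sqrt N$.
\item Suppose the union has volume at most $M\sqrt N\delta^{n-1}$, with $M\ge1$. Then Theorem~\ref{thm:vol} gives $\Delta\gtrsim M^{-6}\sqrt N$. By (ii), some convex set of volume $\lesssim M^6\sqrt N\delta^{n-1}$ contains $\gtrsim M^{-12}N$ tubes. So the concentration in a convex set found in \cite[Theorem 4.5]{Ren} is an endpoint case of Theorem~\ref{thm:vol}.
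\end{enumerate}
\end{Rmk}

Theorem~\ref{thm:vol} can also be read as a structural statement about arbitrary collections.

\begin{Cor}\label{cor:cover}
If $|\bigcup_{T\in\T}T|=V\delta^{n-1}$, then there are convex sets $W_i$ such that every tube of $\T$ is contained in one of them, and
\[
\sum_i|W_i|\lesssim V^{1+1/\sqrt2}\delta^{n-1}.
\]
\end{Cor}

Covering each tube by itself would only give the exponent $2$.

\begin{proof}
We choose the sets greedily. Suppose that $N_i$ tubes remain. Take $W_i$ attaining at least half of their convex density, and remove the $N_i-N_{i+1}$ tubes that it contains. Theorem~\ref{thm:vol}, applied to the remaining tubes, gives
\[
|W_i|\lesssim(N_i-N_{i+1})f(N_i)\delta^{n-1},\qquad f(j)=\min\{1,(V/j^{1-\beta})^{1/\beta^2}\}.
\]
The function $f$ is nonincreasing, and $1-\beta>\beta^2$. Therefore
\[
\sum_i|W_i|\lesssim\delta^{n-1}\sum_{j\ge1}f(j)\lesssim V^{1/(1-\beta)}\delta^{n-1}.\qedhere
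\]
\end{proof}

\section{An example}\label{example}

The following construction is a variant of the quadric example of \cite{Tao}.

\begin{Thm}\label{thm:ex}
For $n\ge5$ and all small $\delta$, there is a collection $\T$ with
\[
N\gtrsim\frac{\delta^{1-n}}{\log(1/\delta)},\qquad\Delta\lesssim\log(1/\delta),\qquad\Big|\bigcup_{T\in\T}T\Big|\lesssim\delta^{\lfloor(n-1)/4\rfloor}.
\]
\end{Thm}

Thus Theorem~\ref{thm:max} fails for $s>n-\lfloor(n-1)/4\rfloor$. For $n\equiv1\pmod4$, the exponent in Corollary~\ref{cor:cover} cannot be lower than $4/3$.

\begin{proof}
Call a probability measure on pairs $(x,y)\in\R^k\times\R^k$ \emph{spread} if it gives mass $\lesssim|K|$ to every translate of $K\times K$, for every centered ellipsoid $K$. By John's theorem, the same then holds for all symmetric convex bodies.

The volume of a centered ellipsoid is comparable to the volume of a coordinate projection times that of the complementary central section. Every parallel section lies in a translate of the central one. By Fubini's theorem, a product of spread measures is therefore spread. For $k=1$, taking $x=0$ and $y$ uniform in $[0,1]$ gives a spread measure.

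For $k=4$, let $(a,b,c)$ be uniform in $[0,1]^2\times[0,1]^2\times[0,1]$. With Euclidean lengths, put
\[
x=(a,\ |a|^2,\ c),\qquad y=(b,\ 2a\cdot b-c,\ |b|^2).
\]
Then $x+ty=(\zeta,u,v)\in\R^2\times\R\times\R$ satisfies
\begin{equation}\label{eq:quadric}
u+tv=|\zeta|^2.
\end{equation}
We check that this measure is spread. Let $P$ be the projection of $K$ to the $\zeta$-plane. Let $2\omega$ be the least width of the section $K\cap\{\zeta=0\}$, attained in the unit direction $(e_1,e_2)$. Then $\omega^2|P|\lesssim|K|$, and there is $g\in\R^2$ such that $|e_1u+e_2v-g\cdot\zeta|\le\omega$ on $K$.

If $(x,y)$ lies in a given translate of $K\times K$, then $a$ and $b$ lie in given translates of $P$. Moreover, each of
\[
e_1|a|^2+e_2c-g\cdot a,\qquad e_1(2a\cdot b-c)+e_2|b|^2-g\cdot b
\]
lies in a given interval of length $2\omega$. For fixed $a,b$, this confines $c$ to an interval of length $\lesssim\omega$. Rotate coordinates by $a'=e_1a+e_2b$ and $b'=-e_2a+e_1b$. The sum of $e_1$ times the first expression and $e_2$ times the second is $|a'|^2-g\cdot a'$. So $a'$ lies in an annulus or disc of area $\lesssim\omega$, while $b'$ lies in a translate of $2P$. The total measure is $\lesssim\omega^2|P|\lesssim|K|$.

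Take the product of $\lfloor d/4\rfloor$ copies of this measure and $d-4\lfloor d/4\rfloor$ copies of the one-dimensional measure. Contract it by a constant factor, so that the tube with center $(x,0)$ and direction $(y,1)$ always lies in the unit ball. By \eqref{eq:quadric}, all these tubes lie within $O(\delta)$ of a fixed smooth graph of codimension $\lfloor d/4\rfloor$. This gives the volume bound.

Let $W$ be a convex set containing one of these tubes, and let $W_t$ be its slice at height $t$. Put $S=W_0+W_{1/4}$. Each $W_t$ with $1/12\le t\le1/6$ contains a translate of $S/3$, so $|S-S|\lesssim|S|\lesssim|W|$. For the tubes contained in $W$, both $x$ and $y$ lie in fixed translates of $4(S-S)$. Hence a random tube lies in $W$ with probability $\lesssim|W|$.

Now sample $\lceil\delta^{-d}\rceil$ tubes independently. There is a fixed family of $\delta^{-O(1)}$ boxes such that every convex subset of the unit ball containing a $\delta$-tube lies in one of these boxes of comparable volume. Chernoff's inequality and a union bound give $\Delta\lesssim\log(1/\delta)$ with positive probability. Finally, $|T\cap T'|>c_0|T|$ forces $T'$ into a bounded dilate of $T$. So a fraction $\gtrsim1/\log(1/\delta)$ of the sample forms an essentially distinct collection.
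\end{proof}

\section{Lemmas}\label{lemma}

We work in a discrete model in which the tubes have thickness one. Fix an integer $R\ge1$ and a number $0<\epsilon\le1$. Let $\cL$ be a finite family of \textbf{lines}
\[
\ell(t)=x_\ell+ty_\ell,\qquad x_\ell,y_\ell\in\R^d,\quad\|y_\ell\|\le R,
\]
with repetitions allowed. A \textbf{point} is a pair $p=(t,z)\in\{1/R,2/R,\dots,1\}\times\Z^d$, and we call $t$ its time. The line $\ell$ \textbf{passes through} $p$ if $\|z-\ell(t)\|\le1$. Each line passes through at most $3^dR$ points. If $\ell$ and $\ell'$ have a common point, then
\begin{equation}\label{eq:common}
\|x_\ell-x_{\ell'}\|\le2+\|y_\ell-y_{\ell'}\|,\qquad\#\{\text{common points}\}\lesssim\frac{R}{1+\|y_\ell-y_{\ell'}\|}.
\end{equation}

Let $B=[-1,1]^d$. A \textbf{body} is a compact convex set $K=-K$ containing $B$. We write $\|\cdot\|_K$ for the norm with unit ball $K$, and $r(K)=\max_{v\in K}\|v\|$. A \textbf{$K$-packet} is a set of the form
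\[
\{\ell\in\cL\colon x_\ell\in x_0+K,\ y_\ell\in y_0+K\}.
\]
We fix $D\ge0$ such that
\begin{equation}\label{eq:D}
\text{for every body $K$, every $K$-packet has at most }e^D|K|\text{ lines.}
\end{equation}
We call $\cL$ \textbf{separated} if every $B$-packet has $O(1)$ lines.

All random variables take finitely many values, and $H$ denotes Shannon entropy. We abbreviate
\[
\lg u=\log(2+u),\qquad\Lambda=\log\log(100R).
\]
A random nonnegative integer with mean $u$ has entropy $O(\lg u)$.

\begin{Def}
A \textbf{configuration} $\cC$ consists of a random line $\ell\in\cL$, a nonempty set $Y(\ell)$ of points through which $\ell$ passes for each possible value of $\ell$, and a point $p$ chosen uniformly from $Y(\ell)$. Let $A(\ell)\ge1$ be the least number such that
\[
\#\{(t,z)\in Y(\ell)\colon t\in I\}\le A(\ell)|I|^\epsilon\,\#Y(\ell)
\]
for all intervals $I$ with $|I|\ge1/R$. We associate to $\cC$ the nonnegative numbers
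\begin{gather*}
h=H(\ell),\qquad m=H(\ell\mid p),\qquad\tau=H(p\mid\ell)=\E\log\#Y(\ell),\\
\sigma=\log(3^dR)-\tau,\qquad a=\E\log A(\ell).
\end{gather*}
We say $\cC$ \textbf{lies in} a packet if $\ell$ always belongs to that packet.
\end{Def}

Here $m$ is the logarithm of a typical multiplicity. The number $\sigma$ measures how sparse the sets $Y(\ell)$ are, and $a$ measures the failure of the usual two-ends condition. We have
\begin{equation}\label{eq:Hp}
\log\#\bigcup_\ell Y(\ell)\ge H(p)=h+\tau-m,
\end{equation}
so our task is to bound $m$ from above.

\begin{Lem}\label{lem:cond}
Let $U$ be a random variable such that either
\begin{enumerate}[(a)]
\item $U$ and $p$ are conditionally independent given $\ell$, or
\item $U$ is a function of $(\ell,p)$.
\end{enumerate}
Then conditioning on $U$ gives a random configuration $\cC_U$, and
\[
\E\,m(\cC_U)=H(\ell\mid p,U)\ge m-H(U\mid p).
\]
In case (a), $\E\,\sigma(\cC_U)=\sigma$ and $\E\,a(\cC_U)=a$. In case (b), these averages exceed $\sigma$ and $a$ by at most $H(U\mid\ell)$.
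\end{Lem}

\begin{proof}
The statement about $m$ is the chain rule. In case (a), the sets $Y(\ell)$ are unchanged. In case (b), conditioning on $U=u$ replaces $Y(\ell)$ by a subset of relative size $\PP(U=u\mid\ell)$. This multiplies $A(\ell)$ by at most the reciprocal of that number. Take logarithms and average.
\end{proof}

\begin{Lem}\label{lem:sep}
Let $t'$ be a random time, conditionally independent of $p=(t,z)$ given $\ell$. Put $\rho=\max(|t-t'|,1/R)$. Then $\E\log(1/\rho)\lesssim1+a$.
\end{Lem}

\begin{proof}
For all $u>0$ we have $\PP(\rho\le u\mid\ell,t')\le\min\{1,A(\ell)(2u)^\epsilon\}$. Integrate against $du/u$ over $(0,1)$.
\end{proof}

The only deep result that we use is the endpoint multilinear Kakeya inequality. It is due to Guth \cite{Guth}, following Bennett, Carbery and Tao \cite{BCT}. We need the form with determinants, which is \cite[Theorem 1]{CV}.

\begin{Thm}\label{thm:guth}
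Consider finitely many doubly infinite tubes $T$ of radius $O(1)$ in $\R^{d+1}$, with unit directions $e(T)$ and weights $w_T\ge0$ of sum $1$. Then
\[
\int_{\R^{d+1}}\Big(\sum_{T_0,\dots,T_d}|\det(e(T_0),\dots,e(T_d))|\prod_{k=0}^dw_{T_k}1_{T_k}\Big)^{1/d}\lesssim1.
\]
\end{Thm}

From it we deduce that the slopes of the lines through a typical point fit into a few convex sets, each no larger than a slice of the union.

\begin{Lem}\label{lem:hull}
For every configuration there is a function $J$ of $(\ell,p)$, and there are a body $K$ and a vector $y_*$ depending only on $(p,J)$, such that $y_\ell\in y_*+K$ and
\[
H(J\mid p)\lesssim\lg\sigma,\qquad\E\log|K|\le h-m+d\sigma+O(\lg\sigma).
\]
\end{Lem}

\begin{proof}
For $y_0,\dots,y_d\in\R^d$, consider the body
\[
Z(y_0,\dots,y_d)=B+\sum_{k=1}^d[-1,1](y_k-y_0).
\]
Summing over lines that pass through $p$, put
\[
F(p)=\sum_{\ell_0,\dots,\ell_d}\PP(\ell_0)\cdots\PP(\ell_d)\,|Z(y_{\ell_0},\dots,y_{\ell_d})|.
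\]

\emph{Step 1: an upper bound for $F$.} Let $M$ be the matrix with columns $y_k-y_0$, and let $\lambda_1,\dots,\lambda_d$ be its singular values. Then $|Z|\lesssim\prod_k(1+\lambda_k)=|\det(M+\Xi)|$, where $\Xi$ is the orthogonal factor in a polar decomposition of $M$. The columns of $\Xi$ lie in $B$, and the determinant is affine in each column. Hence $|Z|\lesssim|\det(M+\Xi')|$ for some matrix $\Xi'$ with entries $\pm1$.

Replace each $\ell$ by the $3^d$ lines
\[
\{(Rt,\ x_\ell+t(y_\ell+v))\colon t\in\R\},\qquad v\in\{0,\pm1\}^d,
\]
each with weight $3^{-d}\PP(\ell)$. If $\ell$ passes through $(t,z)$, then the unit cube centered at $(Rt,z)$ is within $O(1)$ of all of them. Their direction vectors $(1,(y_\ell+v)/R)$ have length $\sim1$. So the inner sum in Theorem~\ref{thm:guth} is $\gtrsim R^{-d}F(p)$ on this cube, and we get $\sum_pF(p)^{1/d}\lesssim R$. Jensen's inequality gives
\begin{equation}\label{eq:Fup}
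dH(p)+\E\log F(p)=d\,\E\log\frac{F(p)^{1/d}}{\PP(p)}\le d\log R+O(1).
\end{equation}

\emph{Step 2: the choice of $J$ and $K$.} Put $\eta=1/(2d+4)$ and $i=\lfloor\log(3^dR/\#Y(\ell))\rfloor$. Fix the values of $p$ and $i$. We label the lines of positive conditional probability in rounds $j=1,2,\dots$.

In round $j$, let $\nu$ be the law of $y_\ell$ conditioned on $p$, on $i$, and on $\ell$ being still unlabelled. Among all translates $y_*+K$ of bodies with $\nu(y_*+K)\ge\eta$, choose one whose volume is at most twice the infimum. Give the label $J=(i,j)$ to the unlabelled lines with slope in $y_*+K$. Each round labels a fraction at least $\eta$ of the remaining mass, so $\E j\le1/\eta$. Also $\E i\le\sigma$. Hence $H(J\mid p)\lesssim\lg\sigma$.

\emph{Step 3: a lower bound for $F$.} In a given round, let $y_0,\dots,y_{d+1}$ be independent with law $\nu$. These points satisfy a nontrivial affine dependence. Dividing by its largest coefficient shows that one of the points is an affine combination of the others, with coefficients in $[-1,1]$. By symmetry, this is true of $y_{d+1}$ with probability at least $2\eta$. In that case $y_{d+1}\in y_0+Z(y_0,\dots,y_d)$.

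It follows that $\nu(y_0+Z)\ge\eta$ with probability at least $\eta$, and then $|Z|\ge|K|/2$ by the choice of $K$. Thus the mean of $|Z|$ is $\gtrsim|K|$.

For $p\in Y(\ell)$ we have $\PP(\ell)=\PP(p)\PP(\ell\mid p)\#Y(\ell)$. The numbers $\#Y(\ell)$ are comparable for lines with the same $i$. Restricting the sum defining $F$ to the lines that are unlabelled at the start of the round, we obtain
\[
F(p)\gtrsim\big(\PP(p)\,\PP(J\mid p)\,\#Y(\ell)\big)^{d+1}|K|
\]
for every possible pair $(\ell,p)$. Take logarithms, average, and use \eqref{eq:Fup}. This gives
\[
\E\log|K|\le H(p)+d\log R-(d+1)\tau+O(\lg\sigma).
\]
The lemma now follows from $H(p)=h+\tau-m$.
\end{proof}

The next lemma sorts the lines that meet a convex cylinder into larger convex sets. A typical point of the line nearly determines which of these sets the line belongs to.

\begin{Lem}\label{lem:book}
Let $(U,t')$ be conditionally independent of $p$ given $\ell$, where $t'\in\{1/R,\dots,1\}$. Suppose that $U$ determines a body $K$ and an affine map $\ell_*(t)=x_*+ty_*$. Put $w=y_\ell-y_*$, and assume that
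\[
\|\ell(t')-\ell_*(t')\|_K\le4,\qquad\|w\|_K\le3R.
\]
Let $\xi=\E\log(1+\|w\|_K)$. Then there are a function $Q$ of $(U,\ell)$ and a body $K'=5(K+[-q,q])$ determined by $(U,Q)$ such that
\begin{enumerate}[(a)]
\item $x_\ell\in x_*+K'$ and $y_\ell\in y_*+K'$;
\item $|K'|\lesssim(1+\|w\|_K)|K|$;
\item $H(Q\mid U,p)\lesssim a+\lg\xi$.
\end{enumerate}
\end{Lem}

\begin{proof}
All distances in this proof are measured in $\|\cdot\|_K$. For each $j\ge1$, fix a maximal $2^{-j}$-separated subset $S_j$ of the unit sphere. By volume comparison, a ball of radius $2^{-j}L$ with $L\ge1$ contains $O(L^d)$ points of $S_j$.

Let $j\ge0$ be minimal with $\|w\|_K\le2^j$. If $j=0$, put $u=0$. Otherwise choose $u\in S_j$ within $2^{-j}$ of $w/\|w\|_K$. Set $Q=(j,u)$ and $q=2^ju$. Then $w\in K+[-q,q]$. Since $x_\ell-x_*=\ell(t')-\ell_*(t')-t'w$, we get (a). The body $K'$ is covered by $O(2^j)$ translates of $10K$, which gives (b).

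For (c), write $p=(t,z)$ and define $\rho$ as in Lemma~\ref{lem:sep}. The vector $v=z-\ell_*(t)$ is determined by $(U,p)$, and
\[
\|v-(t-t')w\|_K\le5.
\]
If $2^j|t-t'|\le20$, then $2^j\lesssim1/\rho$, because also $2^j\lesssim R$. In this case there are only $O(\rho^{-d})$ possible values of $u$. Otherwise $v\ne0$, and $u$ is within $O(2^{-j}/\rho)$ of one of the vectors $\pm v/\|v\|_K$. Again there are $O(\rho^{-d})$ possibilities. Hence, with $k=\lceil\log(1/\rho)\rceil$,
\[
H(Q\mid U,p)\le H(j)+H(k)+d\,\E k+O(1).
\]
We have $\E j\lesssim1+\xi$, and $\E k\lesssim1+a$ by Lemma~\ref{lem:sep}. This proves (c).
\end{proof}

The last lemma is C\'ordoba's planar argument \cite{Cordoba}.

\begin{Lem}\label{lem:plane}
If $\cC$ lies in a $K$-packet with $K=5(B+[-q,q])$, then $m\le D+\sigma+O(\Lambda)$.
\end{Lem}

\begin{proof}
Let $\mu(p)$ be the number of lines of the packet that pass through $p$. Fix $\ell$ in the packet and a power of two $1\le\theta\le8R$. Consider the lines $\ell'$ of the packet that share a point with $\ell$ and satisfy $\theta/2<1+\|y_\ell-y_{\ell'}\|\le\theta$. By \eqref{eq:common}, they lie in a $(2K\cap2\theta B)$-packet. This body has volume $\lesssim\theta$, so there are $\lesssim e^D\theta$ such lines. Each shares $\lesssim R/\theta$ points with $\ell$.

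Summing over $\theta$ gives $\sum_{p\in Y(\ell)}\mu(p)\lesssim e^DR\log(2R)$. By Jensen's inequality on each $Y(\ell)$,
\[
m\le\E\log\mu(p)\le D+\sigma+O(\Lambda).\qedhere
\]
\end{proof}

\section{Multiplicity and convexity}\label{entropy}

We first describe the main step informally, ignoring bounded powers of $R$ and taking $D=0$. From a point $p_0$ there are $e^{2m}$ paths of two lines. Their endpoints lie in a set of size $e^{h-m}$, so a typical endpoint is reached $e^{3m-h}$ times. By Lemmas~\ref{lem:hull} and~\ref{lem:book}, paths with a common endpoint lie in one convex set, and this set holds at most $e^{h-m}$ lines. If multiplicities are bounded by the power $\beta$ of the number of lines, then $3m-h\le\beta(h-m)$. This returns the bound $m\le\beta h$ exactly when $\beta=\sqrt2-1$.

We now make this precise. Given a configuration, form the Markov chain
\[
p_0,\ \ell_1,\ p_1,\ \ell_2,\ p_2,
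\]
in which every adjacent pair has the joint law of $\ell$ and $p$. Write $p_i=(t_i,z_i)$ and $y_i=y_{\ell_i}$. Define
\[
\Theta=\E\log(1+\|y_1-y_2\|),
\]
which measures the typical angle between two lines through a point.

\begin{Prop}\label{prop:main}
For every configuration $\cC$ there are a number $0\le\xi\le\Theta+1$, a random body $K'$, and a random configuration $\cC'$ lying in a $K'$-packet, with the following properties. We have $\E\,\sigma(\cC')=\sigma$ and $\E\,a(\cC')=a$, and
\begin{gather}
\E\log|K'|\le h-m+\xi+d\sigma+O(\lg\sigma),\qquad\E\log r(K')\ge\Theta-O(1),\label{eq:K'}\\
3m\le h+\E\,m(\cC')+D-\Theta+2\sigma+O(a+\Lambda).\label{eq:B}
\end{gather}
If $\cL$ is separated, then also
\begin{equation}\label{eq:A}
3m\le h+\E\,m(\cC')-\xi+O(\sigma+a+\lg\xi).
\end{equation}
\end{Prop}

\begin{proof}
Apply Lemma~\ref{lem:hull} to $(\ell_1,p_0)$, obtaining $J$, $K$ and $y_*$. Put
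\[
U=(p_0,J),\qquad\ell_*(t)=z_0+(t-t_0)y_*,\qquad w=y_2-y_*.
\]
Then $\|\ell_1(t)-\ell_*(t)\|_K\le2$ for $t\in[0,1]$. Since $\ell_1$ and $\ell_2$ both pass through $p_1$,
\begin{equation}\label{eq:meet}
\|\ell_2(t_1)-\ell_*(t_1)\|_K\le4.
\end{equation}
Also $\|w\|_K\le1+\|y_1-y_2\|\le3R$.

Apply Lemma~\ref{lem:book} to $(\ell_2,p_2)$ with $t'=t_1$. It gives $Q$, $K'$ and $\xi\le\Theta+1$. Let $\cC'$ be $(\ell_2,p_2)$ conditioned on $(U,Q)$. It lies in a $K'$-packet, and Lemma~\ref{lem:cond}(a) gives the statements about $\sigma$ and $a$. The first part of \eqref{eq:K'} follows from Lemmas~\ref{lem:hull} and~\ref{lem:book}(b). The second holds because $y_2-y_1\in K'+K\subset2K'$.

Next we count paths. Let $\Omega=H(\ell_1,p_1\mid U,\ell_2)$. The Markov property gives $H(\ell_1,p_1,\ell_2\mid p_0)=2m+\tau$. Since $H(J\mid p_0)\lesssim\lg\sigma$,
\[
H(\ell_2\mid U)\ge2m+\tau-\Omega-O(\lg\sigma).
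\]
On the other hand,
\[
h+\tau-m=H(p_2)\ge H(p_2\mid U)=H(\ell_2\mid U)+\tau-H(\ell_2\mid U,p_2).
\]
By Lemma~\ref{lem:book}(c),
\[
H(\ell_2\mid U,p_2)\le H(\ell_2\mid U,Q,p_2)+H(Q\mid U,p_2)\le\E\,m(\cC')+O(a+\lg\xi).
\]
Combining these three inequalities with $\tau=\log(3^dR)-\sigma$, we obtain
\begin{equation}\label{eq:core}
3m\le h+\E\,m(\cC')+\Omega-\log R+\sigma+O(a+\lg\sigma+\lg\xi).
\end{equation}
It remains to estimate $\Omega$ in two ways.

\emph{Proof of \eqref{eq:B}.} We have
\[
\Omega\le H(\ell_1\mid\ell_2,p_0)+H(p_1\mid\ell_1,\ell_2).
\]
By \eqref{eq:common}, the second term is at most $\log R-\Theta+O(1)$. For the first term, apply Lemma~\ref{lem:book} to $(\ell_1,p_0)$. This time we take $\ell_2$ in the roles of both $U$ and $\ell_*$, with the body $B$ and the time $t_1$. Call the resulting variable $Q_1$. Conditioned on $(\ell_2,Q_1)$, the pair $(\ell_1,p_0)$ is a configuration to which Lemma~\ref{lem:plane} applies. By Lemmas~\ref{lem:cond}(a) and~\ref{lem:book}(c),
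\[
H(\ell_1\mid\ell_2,p_0)\le H(\ell_1\mid\ell_2,Q_1,p_0)+H(Q_1\mid\ell_2,p_0)\le D+\sigma+O(a+\Lambda).
\]
Substitute in \eqref{eq:core}, and note that $\lg\sigma+\lg\xi\lesssim\Lambda$.

\emph{Proof of \eqref{eq:A}.} We also have
\[
\Omega\le H(p_1\mid U,\ell_2)+H(\ell_1\mid p_0,p_1).
\]
Given $(U,\ell_2)$, condition \eqref{eq:meet} leaves $\lesssim R/(1+\|w\|_K)$ possible points $p_1$. So the first term is at most $\log R-\xi+O(1)$.

Put $\rho=\max(|t_0-t_1|,1/R)$. The slope of a line through $p_0$ and $p_1$ is determined up to $O(1/\rho)$. Given the slope, its intercept is determined up to $O(1)$. Since $\cL$ is separated, there are $O(\rho^{-d})$ such lines. By Lemma~\ref{lem:sep}, the second term is $O(1+a)$. Substitute in \eqref{eq:core}.
\end{proof}

\section{Proof of Theorem \ref{thm:vol}}\label{pf1}

\begin{Prop}\label{prop:one}
If $\cL$ is separated, then every configuration satisfies
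\[
m\le\beta h+\beta^2D+O(1+\sigma+a).
\]
\end{Prop}

\begin{proof}
Let $C_0$ be a large constant, and put
\[
X=\sup_{\cC}\big(m-\beta h-\beta^2D-C_0(\sigma+a)\big).
\]
The supremum is over all configurations on the fixed family $\cL$. It is finite, since $m\le\log\#\cL$.

Apply Proposition~\ref{prop:main} to any $\cC$. By \eqref{eq:D} we have $h(\cC')\le D+\log|K'|$. The definition of $X$ and \eqref{eq:K'} give
\[
\E\,m(\cC')\le X+\beta(h-m+\xi)+(\beta+\beta^2)D+C_0(\sigma+a)+O(1+\sigma).
\]
Insert this in \eqref{eq:A}. With a constant $C$ independent of $C_0$, we get
\[
(3+\beta)m\le(1+\beta)(h+\beta D)+X+(C_0+C)(\sigma+a)+\big(C\lg\xi-(1-\beta)\xi\big).
\]
The last bracket is bounded above. Choose $C_0\ge C$ and divide by $3+\beta$. Since $1+\beta=\beta(3+\beta)$, taking the supremum over $\cC$ gives $X\le X/(3+\beta)+O(1)$. Hence $X\le O(1)$.
\end{proof}

We now pass from tubes to lines. This reduction will be used for both theorems. Split the directions into $O(1)$ small caps. It suffices to treat the tubes of one cap, since passing to a subcollection does not increase $\Delta$. After a rotation, all directions are within angle $1/10$ of the last coordinate axis. For an integer $R\sim1/\delta$, use the coordinates
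\begin{equation}\label{eq:coord}
t=(x_n+2)/4,\qquad z=R(x_1,\dots,x_d)/4.
\end{equation}
The axes of the tubes form a family $\cL$ as in Section~\ref{lemma}. The points of that section come from a cubic lattice of spacing $4/R$. The tubes of a $K$-packet lie in a convex set of the form
\[
\{0\le t\le1,\ z\in x_0+ty_0+CK\},
\]
whose volume in the original coordinates is $\lesssim\delta^d|K|$. So \eqref{eq:D} holds with $D=\log\Delta+O(1)$. The tubes of a $B$-packet lie in the unit ball and within $O(\delta)$ of one line. They are essentially distinct, so there are $O(1)$ of them. Thus $\cL$ is separated.

For Theorem~\ref{thm:vol}, take $\epsilon=1$ and $R=\lceil C/\delta\rceil$ with $C$ large. Let $\ell$ be uniform in $\cL$. Let $Y(\ell)$ consist of the points through which $\ell$ passes at the times of the middle third of its tube. The lattice cubes centered at these points lie in the tube, and $\sigma+a\lesssim1$. By \eqref{eq:Hp} and Proposition~\ref{prop:one},
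\[
\Big|\bigcup_{T\in\T}T\Big|\gtrsim\delta^ne^{h+\tau-m}\gtrsim\delta^{n-1}N^{1-\beta}\Delta^{-\beta^2}.
\]
This is the theorem, as $1-\beta=2-\sqrt2$ and $\beta^2=3-2\sqrt2$.\qed

\section{Proof of Theorem \ref{thm:max}}\label{pf2}

To get the additive constant in $s$, we have to use the gain $-\Theta$ in \eqref{eq:B}. We also have to track the coefficient of $\sigma$. Put
\[
\varphi(K)=\log|K|-(1-\beta)\log r(K),\qquad\kappa=\frac{2+\beta d}{2+\beta}.
\]

\begin{Prop}\label{prop:two}
Every configuration lying in a $K$-packet satisfies
\[
m\le D+\beta\varphi(K)+\kappa\sigma+O(a+\Lambda).
\]
\end{Prop}

\begin{proof}
Let $C_0$ be a large constant. For a configuration $\cC$ lying in a $K$-packet, define
\[
\Phi=m-D-\beta\varphi(K)-\kappa\sigma-C_0a,\qquad g=\log r(K)-\Theta.
\]
Let $X$ be the supremum of $\Phi$ over all such pairs $(\cC,K)$ on $\cL$. It is finite, since $m\le\log\#\cL$ and $|K|\gtrsim r(K)\ge1$. We prove two bounds for $\Phi$. The first is useful when $g$ is small, and the second when $g$ is large.

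\emph{Step 1: large angles.} Apply Proposition~\ref{prop:main}. By \eqref{eq:K'} and $\xi\le\Theta+1$,
\[
\E\,\varphi(K')\le h-m+\beta\Theta+d\sigma+O(\Lambda).
\]
By the definition of $X$,
\[
\E\,m(\cC')\le X+D+\beta\,\E\,\varphi(K')+\kappa\sigma+C_0a.
\]
Insert both in \eqref{eq:B}. With $C$ independent of $C_0$, we get
\[
(3+\beta)m\le(1+\beta)h+2D-(1-\beta^2)\Theta+(2+\beta d+\kappa)\sigma+(C_0+C)a+X+C\Lambda.
\]
Now $h\le D+\log|K|$ and $2+\beta d+\kappa=(3+\beta)\kappa$. Choose $C_0\ge C$ and divide by $3+\beta$. The result is
\begin{equation}\label{eq:broad}
\Phi\le\beta(1-\beta)g+\frac{X}{3+\beta}+O(\Lambda).
\end{equation}

\emph{Step 2: small angles.} For each $p$, choose a line $\ell_p$ in the support of the law of $\ell$ given $p$, so as to minimize $\E[\log(1+\|y_\ell-y_{\ell_p}\|)\mid p]$. Let $\theta$ be the least power of two that is at least $1+\|y_\ell-y_{\ell_p}\|$. Then
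\[
\E\log\theta\le\Theta+1,\qquad1\le\theta\le6\min(R,r(K)),\qquad H(\theta)\lesssim\Lambda.
\]
Put $G=(\theta,\lfloor x_\ell/\theta\rfloor,\lfloor y_\ell/\theta\rfloor)$, with integer parts taken in each coordinate. This is a function of $(\ell,p)$. Clearly $H(G\mid\ell)\le H(\theta)$. By \eqref{eq:common}, applied to $\ell$ and $\ell_p$, we also have $H(G\mid p)\le H(\theta)+O(1)$.

The configuration $\cC_G$ lies in a $K_\theta$-packet centered at any one of its lines, where $K_\theta=2K\cap\theta B$. We have $r(K_\theta)\sim\theta$. Take $v\in K$ with $\|v\|=r(K)$. The sets
\[
K_\theta+3k\theta v/r(K),\qquad k\in\Z,\quad0\le k\le r(K)/(3\theta),
\]
are disjoint and lie in $3K$. So $|K_\theta|\lesssim|K|\theta/r(K)$, and therefore
\[
\E\,\varphi(K_\theta)\le\varphi(K)-\beta g+O(1).
\]
Apply the definition of $X$ to $(\cC_G,K_\theta)$, and average using Lemma~\ref{lem:cond}(b). This gives
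\begin{equation}\label{eq:narrow}
\Phi\le X-\beta^2g+O(\Lambda).
\end{equation}

\emph{Step 3.} Add $\beta$ times \eqref{eq:broad} to $1-\beta$ times \eqref{eq:narrow}. The terms in $g$ cancel. Taking the supremum, we get
\[
X\le\Big(1-\beta+\frac{\beta}{3+\beta}\Big)X+O(\Lambda).
\]
The coefficient of $X$ on the right is less than $1$, so $X\le O(\Lambda)$.
\end{proof}

We remove the term $a$ by Wolff's two-ends reduction \cite{Wolff}. Put $\gamma=n-s$. A direct computation gives
\begin{equation}\label{eq:exp}
\gamma=\beta(d-1+\beta),\qquad s-1-\kappa=\beta(d-1-\beta)>0.
\end{equation}

\begin{Prop}\label{prop:disc}
Let $R$ be a power of two. For each $\ell\in\cL$, let $Y(\ell)$ be any set of points through which $\ell$ passes. Then
\begin{equation}\label{eq:disc}
\#\bigcup_\ell Y(\ell)\gtrsim e^{-D}R^{1-\gamma-(n+1)\epsilon}\sum_\ell\Big(\frac{\#Y(\ell)}{R}\Big)^s.
\end{equation}
\end{Prop}

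\begin{proof}
Discard the lines with $Y(\ell)$ empty. For each remaining line, choose a dyadic interval $I=(t_I,t_I+u]\subset(0,1]$ with $u\ge1/R$ that maximizes
\[
u^{-\epsilon}\,\#\{(t,z)\in Y(\ell)\colon t\in I\}.
\]
Let $Y'(\ell)$ be the part of $Y(\ell)$ with time in $I$. Then $\#Y'(\ell)\ge R^{-\epsilon}\#Y(\ell)$. At the cost of a factor $O(\log^2(2R))$ in the sum in \eqref{eq:disc}, we may assume that $u$ is the same for all lines, and that $\#Y'(\ell)\sim\lambda uR$ for a common $\lambda\lesssim1$.

Group the lines according to $I$ and to the cube containing $\ell(t_I)$ in a grid of side $uR$. Each point belongs to the sets $Y'(\ell)$ of only $O(1)$ groups. So it suffices to prove \eqref{eq:disc} for one group, say with $N_1$ lines.

Substitute $t=t_I+u\tilde t$. The group becomes a family as in Section~\ref{lemma} with $\tilde R=uR$, intercepts $\ell(t_I)$ and slopes $uy_\ell$. A $K$-packet of the new family is contained in a $(2K/u)$-packet of the old one. So we may take $\tilde D=D+d\log(2/u)$. The whole group lies in one $\tilde RB$-packet, and $\beta\varphi(\tilde RB)=\gamma\log\tilde R+O(1)$ by \eqref{eq:exp}.

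Choose $\ell$ uniformly in the group, and $p$ uniformly in $Y'(\ell)$. Then $\sigma=\log(1/\lambda)+O(1)$. The maximality of $I$ gives $a\lesssim1$, since every interval of length at least $1/\tilde R$ is covered by $O(1)$ dyadic intervals of comparable length. By \eqref{eq:Hp} and Proposition~\ref{prop:two},
\begin{align*}
\#\bigcup_\ell Y'(\ell)&\gtrsim(\log100R)^{-O(1)}\,N_1\lambda uR\cdot e^{-D}u^d(uR)^{-\gamma}\lambda^\kappa\\
&=(\log100R)^{-O(1)}\,e^{-D}R^{1-\gamma}N_1u^s\lambda^{1+\kappa}.
\end{align*}
By \eqref{eq:exp}, $u^s\lambda^{1+\kappa}\gtrsim(u\lambda)^s$. Finally, $u\lambda\gtrsim R^{-\epsilon}\#Y(\ell)/R$ for every line of the group, and $s\le n$. This proves \eqref{eq:disc}.
\end{proof}

We can now finish the proof of Theorem~\ref{thm:max}. Reduce to one cap of directions, and use the coordinates \eqref{eq:coord} with $R$ a power of two satisfying $1/(2\delta)<R\le1/\delta$. Translate all the tubes and the sets $Y(T)$ by one vector, chosen uniformly from a cell of the lattice. The axis of each tube then passes through every lattice point of that tube, in the sense of Section~\ref{lemma}.

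Let $Y(\ell)$ be the set of lattice points in the translate of $Y(T)$. Averaging over the translation, we have
\[
\E\,\#\bigcup_\ell Y(\ell)\sim\delta^{-n}\Big|\bigcup_TY(T)\Big|,\qquad\E\,\frac{\#Y(\ell)}{R}\sim\frac{|Y(T)|}{|T|}.
\]
Take the expectation of \eqref{eq:disc}, and apply Jensen's inequality to the convex function $v\mapsto v^s$. Since $e^D\lesssim\Delta$, this gives \eqref{eq:shade} after renaming $\epsilon$.

For \eqref{eq:max}, let $S$ be any measurable set and take $Y(T)=T\cap S$. By H\"older's inequality and \eqref{eq:shade},
\[
\int_S\sum_T1_T\lesssim\big(\delta^{s-n-\epsilon}\Delta|S|\big)^{1/s}\Big(\sum_T|T|\Big)^{1/s'}.
\]
Apply this to each of the $O(\log(1/\delta))$ nonempty sets $S=\{2^j\le\sum_T1_T<2^{j+1}\}$. It bounds $2^j|S|^{1/s'}$, and summing over $j$ gives \eqref{eq:max}.\qed

\begin{thebibliography}{99}

\bibitem{BCT} J. Bennett, A. Carbery and T. Tao, \emph{On the multilinear restriction and Kakeya conjectures}, Acta Math. \textbf{196} (2006), 261--302.

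\bibitem{CV} A. Carbery and S. I. Valdimarsson, \emph{The endpoint multilinear Kakeya theorem via the Borsuk--Ulam theorem}, J. Funct. Anal. \textbf{264} (2013), 1643--1663.

\bibitem{Cordoba} A. C\'ordoba, \emph{The Kakeya maximal function and the spherical summation multipliers}, Amer. J. Math. \textbf{99} (1977), 1--22.

\bibitem{Guth} L. Guth, \emph{The endpoint case of the Bennett--Carbery--Tao multilinear Kakeya conjecture}, Acta Math. \textbf{205} (2010), 263--286.

\bibitem{GWZ} L. Guth, H. Wang and J. Zahl, \emph{A streamlined proof of the Kakeya set conjecture in $\R^3$}, arXiv:2601.14411.

\bibitem{GZ} L. Guth and J. Zahl, \emph{Polynomial Wolff axioms and Kakeya-type estimates in $\R^4$}, Proc. Lond. Math. Soc. \textbf{117} (2018), 192--220.

\bibitem{HRZ} J. Hickman, K. M. Rogers and R. Zhang, \emph{Improved bounds for the Kakeya maximal conjecture in higher dimensions}, Amer. J. Math. \textbf{144} (2022), 1511--1560.

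\bibitem{KT} N. H. Katz and T. Tao, \emph{New bounds for Kakeya problems}, J. Anal. Math. \textbf{87} (2002), 231--263.

\bibitem{KZ} N. H. Katz and J. Zahl, \emph{A Kakeya maximal function estimate in four dimensions using planebrushes}, Rev. Mat. Iberoam. \textbf{37} (2021), 317--359.

\bibitem{Kul} N. Kulkarni, \emph{A Kakeya estimate for sticky sets using a planebrush}, arXiv:2611.41538.

\bibitem{Ren} Q. Ren, \emph{On the union of essentially distinct $\delta$-tubes}, arXiv:1908.06000.

\bibitem{Tao} T. Tao, \emph{A new bound for finite field Besicovitch sets in four dimensions}, Pacific J. Math. \textbf{222} (2005), 337--363.

\bibitem{WZ} H. Wang and J. Zahl, \emph{Volume estimates for unions of convex sets, and the Kakeya set conjecture in three dimensions}, arXiv:2502.17655.

\bibitem{XWang} X. Wang, \emph{OpenAI's proof of the local smoothing conjecture: A harmonic analytic perspective}, arXiv:2611.30274.

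\bibitem{Wolff} T. Wolff, \emph{An improved bound for Kakeya type maximal functions}, Rev. Mat. Iberoam. \textbf{11} (1995), 651--674.

\bibitem{Zahl} J. Zahl, \emph{New Kakeya estimates using Gromov's algebraic lemma}, Adv. Math. \textbf{380} (2021), 107596.

\bibitem{ZahlSurvey} J. Zahl, \emph{A survey of the Kakeya conjecture, 2000--2025}, arXiv:2512.09397.

\end{thebibliography}

\end{document}
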